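\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}

\newcommand\Hc{\mathcal H}
\newcommand\Fc{\mathcal F}
\newcommand\Ac{\mathcal A}
\newcommand\eps{\varepsilon}
\newcommand\cf{\chi_{fat}}
\newcommand\Ex{\mathbb E}

\title{Decomposing multiple coverings with the least possible overlap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if the members of a hereditary hypergraph family are $(q+1)$-colorable once their edges are large, then those with edges of size at least $k^{O(1)}$ have $k$ hitting sets such that no vertex lies in more than $q$ of them. The converse also holds.
The case $q=1$ confirms the conjecture that decomposability into two coverings implies decomposability into many.
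The case $q=2$ gives a half-integral form of Pach's conjecture: every thick finite covering by translates of a plane convex body contains $k$ coverings that use each translate at most twice.
We also prove two bounds that are linear in $k$. Edges of size $O_\eps(k)$ suffice if each edge may miss $\eps k$ of the sets, and edges of size $k$ suffice if each vertex may lie in $k^{o(1)}$ of them.
\end{abstract}

\section{Introduction}

A hypergraph $\Hc=(V,E)$ is \emph{$m$-heavy} if each of its edges has at least $m$ vertices. Its \emph{trace} on $X\subseteq V$ has vertex set $X$ and edges $e\cap X$. A family $\Fc$ of finite hypergraphs is \emph{hereditary} if it is closed under taking traces and deleting edges. The primal and dual hypergraphs of any geometric range space form such families. Following Dam\'asdi and P\'alv\"olgyi \cite{disks}, we write $\cf(\Fc)$ for the least $r$ such that, for some $m$, all $m$-heavy members of $\Fc$ have an $r$-coloring without monochromatic edges.

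A \emph{hitting set} is a set of vertices that meets every edge. In a dual hypergraph the vertices are geometric objects, and the hitting sets are the coverings. Thus $\cf\le2$ says that thick coverings split into two coverings. It has been conjectured that in a hereditary family they then split into any number $k$ of coverings, and that thickness polynomial, or even linear, in $k$ might be enough \cite{oldsurvey,survey}.

Many natural families have $\cf>2$. The value is three for unit disks \cite{unsplittable,three}, and four for points and arbitrary disks \cite{disks}. Does any decomposition into many coverings survive in these cases? Define the \emph{overlap} of sets $S_1,\dots,S_k$ as the largest number of indices $i$ for which $S_i$ contains the same vertex. Our main theorem shows that the least overlap with which one can find arbitrarily many hitting sets is exactly $\cf-1$.

\begin{theorem}\label{thm:main}
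Let $\Fc$ be a hereditary family and let $q\ge1$. Then $\cf(\Fc)\le q+1$ if and only if there is a $C$ such that, for every $k\ge2$, every $k^C$-heavy member of $\Fc$ has $k$ hitting sets with overlap at most $q$.
\end{theorem}

For $q=1$ this is the above conjecture, with a polynomial bound. Pach's conjecture that translates of a plane convex body are cover-decomposable fails already for the disk \cite{unsplittable}. The case $q=2$ shows that it becomes true if each translate can be used twice.

\begin{corollary}\label{cor:geom}
For every plane convex body $K$ there is a $C$ such that, for every $k\ge2$, every finite $k^C$-fold covering of a planar set by translates of $K$ contains $k$ coverings with overlap at most two. For coverings by arbitrary disks the same holds with overlap at most three.
\end{corollary}

We do not know whether $k^C$ can be replaced by $Ck$. We prove that it can if each edge is allowed to miss an arbitrarily small fraction of the sets.

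\begin{theorem}\label{thm:linear}
Let $\Fc$ be hereditary with $\cf(\Fc)\le q+1$, where $q\ge1$. There is a $C$ such that, for every $k$ and every $0<\eps\le1/2$, every member of $\Fc$ has $k$ vertex sets with overlap at most $q$ such that each edge of size at least $\eps^{-C}k$ meets at least $(1-\eps)k$ of them.
\end{theorem}

In particular, whenever $\cf=2$, there is a $k$-coloring in which every edge of size at least $C'k$ contains $99\%$ of the colors. We also get a linear bound with no exceptions, at the price of a slowly growing overlap.

\begin{theorem}\label{thm:overlap}
Let $\Fc$ be hereditary with $\cf(\Fc)<\infty$. There is a $C$ such that, for every $m\ge4$, every $m$-heavy member of $\Fc$ has $m$ hitting sets with overlap at most $2^{C(\log\log m)^2}$.
\end{theorem}

Theorem \ref{thm:main} implies that the single number $\cf$ decides every problem in which large edges must not be confined to certain sets of colors.

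\begin{theorem}\label{thm:rules}
Let $\Fc$ be hereditary with $\cf(\Fc)=q+1$, where $1\le q<\infty$. Let $\Ac$ be a nonempty family of subsets of a finite set $\Gamma$ of colors. The following are equivalent.
\begin{enumerate}
\item For some $m$, every $m$-heavy member of $\Fc$ can be colored from $\Gamma$ so that no edge has all its colors in one member of $\Ac$.
\item $\Gamma$ is not the union of at most $q$ members of $\Ac$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:colors}
For such a family and $k\ge2$, the least number of colors with which all sufficiently large edges can be given $k$ different colors is $q(k-1)+1$. Moreover, for every $\eps>0$ there is a $C$ such that, for every $n$, each member has an $n$-coloring in which every edge of size at least $Cn$ contains at least $(1/q-\eps)n$ colors.
\end{corollary}

The main step of the proofs is to turn proper colorings, where an edge may have just one vertex of a second color, into robust ones. We do this for edges of comparable size in Section \ref{sec:2} and for all large edges in Section \ref{sec:3}. Theorems \ref{thm:main} and \ref{thm:linear} follow in Section \ref{sec:4}, and Theorem \ref{thm:overlap} in Section \ref{sec:5}. Section \ref{sec:6} contains the remaining proofs, and Section \ref{sec:7} lists some questions.

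\subsubsection*{Related results}
Let $m_k$ be the least $m$ for which all $m$-heavy members of a hereditary family have $k$ disjoint hitting sets. Berge \cite{berge} proved that $m_2=2$ implies $m_k=k$. According to the survey \cite{survey}, no other value of $m_2$ was known to make every $m_k$ finite. Geometric arguments give a linear bound for translates of a convex polygon \cite{GV} and a polynomial one for octants \cite{octants}. Colorings with $O(k)$ colors that put $k$ colors in every large disk appear in \cite{ranges}.

P\'alv\"olgyi \cite{note} recently showed that $m_3$ can be about $\frac83m_2$. He also bounded the integrality gap of the weighted hitting set problem when $\cf=2$, and stated the extension to every finite $\cf$. By duality, this gives a random hitting set of an $m$-heavy member that contains each vertex with probability $O(1/m)$. However, the overlap of independent samples is controlled only in terms of $|V|$. None of our bounds depends on $|V|$.

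\medskip
We will use the hypothesis in the following form. Call $\Hc$ \emph{$(r,h)$-colorable} if every $X\subseteq V$ has an $r$-coloring in which no set $e\cap X$ of size at least $h$ is monochromatic.

\begin{obs}\label{obs:basic}
If $\Fc$ is hereditary and $\cf(\Fc)\le r$, then there is an $h$ such that all members of $\Fc$ are $(r,h)$-colorable. An $(r,h)$-colorable hypergraph has VC-dimension at most $r(h-1)$, and its traces are $(r,h)$-colorable.
\end{obs}

Indeed, as noted in \cite{note}, any $r$-coloring of a larger shattered set has a monochromatic trace of size $h$.

In Sections \ref{sec:2}--\ref{sec:5}, $\Hc=(V,E)$ is an $(r,h)$-colorable hypergraph with $r,h\ge2$, and all constants depend only on $r$ and $h$. The constants $C_1,C_2,\dots$ are positive integers. For convenience we count the empty set as an edge and allow empty classes in partitions. We write $\log$ for the logarithm to base two.

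\section{A coloring that splits edges of comparable size}\label{sec:2}

Put $\kappa=\exp(2r+1)$ and $c_0=\lceil4r\kappa8^h\rceil$. Fix $0<\eta\le1/2$ and $s$ with $\eta s\ge c_0$. A \emph{piece} is a set $f$ of at least $\eta s$ vertices that is contained in some edge $e(f)$ of size at most $s$.

Our main lemma says that two random pieces through a common vertex have a large intersection. Like the argument of \cite{note}, its proof applies the coloring hypothesis to a random sample. It can be viewed as a weighted relative of the Ramsey theorems for sparse random sets \cite{RR,CG}.

\begin{lemma}\label{lem:intersect}
There is a constant $C_1$ with the following property. Let $f$ be a random piece with any distribution $\mu$, and put $d(v)=\Pr(v\in f)$ and $d(u,v)=\Pr(u,v\in f)$. Then
\[
\sum_{v:\,d(v)>0}\ \sum_{u\ne v}\frac{d(u,v)^2}{d(v)}\ge\eta^{C_1}s^2 .
\]
\end{lemma}

\begin{proof}
Write the left side as $\gamma s^2$. Number the vertices with $d(v)>0$ as $1,\dots,n$ so that $d(1)\ge\dots\ge d(n)$. Their total weight $W=\sum_i d(i)=\Ex|f|$ lies between $\eta s$ and $s$. Put
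\[
\delta=\frac1{2\kappa}\Big(\frac{\eta}{2r8^h}\Big)^h,\qquad p=\frac\delta s,\qquad \lambda_j=\frac{\delta\eta}{2r8^j}.
\]
Since $\eta\le1/2$, it is enough to prove $\gamma\ge\lambda_h^{2h}$. Suppose that $\sqrt\gamma<\lambda_h^h$.

\subsubsection*{A color class of a random sample}
Let $X$ contain each of $1,\dots,n$ independently with probability $p$, independently of $f$. Color $X$ as in the definition of $(r,h)$-colorability, and let $U$ be a color class of largest $d$-weight. Let $b_i$ be the indicator of $i\in U$, and let $\beta_i=\Ex(b_i\mid b_1,\dots,b_{i-1})$. Then $\sum_i d(i)\Ex\beta_i\ge pW/r$.

For every $t$ and $S\subseteq[t]$ we have $\Pr(U\cap[t]=S)\le p^{|S|}$. So the entropy of $(b_1,\dots,b_t)$ is at least $\sum_{i\le t}\Ex\beta_i\ln(1/p)$. By the chain rule it is at most $\sum_{i\le t}\Ex(\beta_i\ln(1/\beta_i)+\beta_i)$. With $\psi(\beta)=\beta\ln(\beta/p)-\beta$, this gives $\sum_{i\le t}\Ex\psi(\beta_i)\le0$ for every $t$. The weights are nonincreasing, so summation by parts yields
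\[
\sum_i d(i)\,\Ex\psi(\beta_i)\le0 .
\]
We have $\psi(\beta)\ge-p$ for all $\beta$, and $\psi(\beta)\ge2r\beta$ for $\beta>\kappa p$. Hence
\[
\sum_i d(i)\,\Ex\big(\beta_i\mathbf 1_{\beta_i>\kappa p}\big)\le \frac{pW}{2r}.
\]

Put $x_i=b_i\mathbf 1_{\beta_i\le\kappa p}$ and $y_i=\beta_i\mathbf 1_{\beta_i\le\kappa p}$. Thus $y_i=\Ex(x_i\mid b_1,\dots,b_{i-1})$ and $y_i\le\kappa p$. Call $i$ \emph{selected} if $x_i=1$, and let $M_j$ be the expected number of $j$-element sets of selected vertices in $f$. We have shown that
\begin{equation}\label{eq:start}
M_0=1,\qquad M_1\ge\frac{pW}{2r}\ge\lambda_0 .
\end{equation}
If $h$ vertices of $f$ are selected, then they have the same color, so $e(f)$ contains a further vertex of $X$. Therefore
\begin{equation}\label{eq:end}
M_h\le(sp)^{h+1}=\delta^{h+1}<\lambda_h^h .
\end{equation}

\subsubsection*{Counting selected sets}
We show that $M_j$ cannot decrease this fast. Fix $j$ with $M_j>0$. Let $Z(f,u)$ be the number of $j$-element sets of selected vertices in $f\cap[u-1]$. For fixed $f$, it is determined by $b_1,\dots,b_{u-1}$. Conditioning on the variables before the largest vertex of a set, we get
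\[
M_{j+1}=\Ex\sum_{u\in f}Z(f,u)y_u,\qquad
M_{j+2}=\Ex\sum_{\substack{u,v\in f\\u<v}}Z(f,u)x_uy_v .
\]
Let $M'$ be the last expression with $x_u$ replaced by $y_u$.

For a $j$-element set $J$ of selected vertices in $f$, let $Y_J$ be the sum of $y_u$ over those $u\in f$ that come after all of $J$. Then $M_{j+1}=\Ex\sum_JY_J$. By $y_u\le\kappa p$ and the Cauchy--Schwarz inequality,
\[
M'\ge\frac12\,\Ex\sum_J\big(Y_J^2-\kappa pY_J\big)\ge\frac12\Big(\frac{M_{j+1}^2}{M_j}-\kappa pM_{j+1}\Big).
\]

Next, $M_{j+2}-M'=\sum_v\Ex(y_v\Delta_v)$, where
\[
\Delta_v=\sum_{u<v}w_{uv}(x_u-y_u),\qquad w_{uv}=\sum_{f\ni u,v}\mu(f)Z(f,u).
\]
For fixed $f$ we have $\Ex Z(f,u)^2\le\Ex4^{|f\cap X|}\le\exp(3\delta)\le4$. So $\Ex w_{uv}^2\le4d(u,v)^2$, by the triangle inequality in $L^2$. The terms of $\Delta_v$ are martingale differences, and the conditional variance of $x_u$ is at most $\kappa p$. Thus $\Ex\Delta_v^2\le4\kappa p\sum_{u<v}d(u,v)^2$. Using Cauchy--Schwarz again,
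\[
|M_{j+2}-M'|\le2(\kappa p)^{3/2}\sum_v\Big(\sum_{u<v}d(u,v)^2\Big)^{1/2}
\le2(\kappa p)^{3/2}\sqrt{W\gamma s^2}\le2(\kappa\delta)^{3/2}\sqrt\gamma\le\sqrt\gamma .
\]
Altogether,
\begin{equation}\label{eq:rec}
M_{j+2}\ge\frac{M_{j+1}}2\Big(\frac{M_{j+1}}{M_j}-\kappa p\Big)-\sqrt\gamma .
\end{equation}

We claim that $M_{j+1}\ge\lambda_jM_j$ for $0\le j\le h-1$. For $j=0$ this is \eqref{eq:start}. Suppose that it holds up to some $j\le h-2$. The assumption $\eta s\ge c_0$ gives $\kappa p\le\lambda_j/2$. Also, $\lambda_{j+1}M_{j+1}\ge\lambda_0\cdots\lambda_{j+1}\ge\lambda_h^h>\sqrt\gamma$. So \eqref{eq:rec} gives
\[
M_{j+2}\ge(\lambda_j/4-\lambda_{j+1})M_{j+1}=\lambda_{j+1}M_{j+1}.
\]
This proves the claim. It follows that $M_h\ge\lambda_h^h$, contradicting \eqref{eq:end}.
\end{proof}

Duality turns this statement about an average piece into one about every piece.

\begin{lemma}\label{lem:dual}
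Each vertex $v$ can be given a probability distribution $\nu_v$ on the edges of size at most $s$ so that every piece $f$ contains a vertex $v$ with
\[
\sum_{u\in f\setminus\{v\}}\Pr_{g\sim\nu_v}(u\in g)\ge\eta^{C_1}s .
\]
\end{lemma}

\begin{proof}
We may assume that pieces exist. Consider the game in which one player chooses $f$, the other chooses $(\nu_v)_{v\in V}$, and the payoff is the sum of the left side over all $v\in f$. Given a distribution $\mu$ of $f$, let $\nu_v$ be the distribution of $e(f)$ conditioned on $v\in f$, or anything if $d(v)=0$. For $d(v)>0$ we have $\Pr_{g\sim\nu_v}(u\in g)\ge d(u,v)/d(v)$, so the expected payoff is at least $\eta^{C_1}s^2$ by Lemma \ref{lem:intersect}. By the minimax theorem, a single choice of $(\nu_v)$ achieves this payoff against every $f$. As $|f|\le s$, the lemma follows.
\end{proof}

The next proof uses the two-pass greedy coloring of Kreutzer, Oum, Seymour, van der Zypen and Wood \cite{majority}.

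\begin{lemma}\label{lem:split}
There is a constant $C_2$ such that, for every integer $L\ge2$ and every $\sigma\ge c_0$, the vertices can be colored with at most $L^{C_2}$ colors so that every edge $e$ with $|e|\le2^L\sigma$ has fewer than $\max(|e|/L,\sigma)$ vertices of each color.
\end{lemma}

\begin{proof}
Put $\eta=1/(2L)$ and $s_j=2^jL\sigma$ for $j\in[L]$. Let $\nu^j_v$ be given by Lemma \ref{lem:dual} for $\eta$ and $s_j$. For $u\ne v$ put
\[
w(v,u)=\sum_{j=1}^L\frac1{s_j}\Pr_{g\sim\nu_v^j}(u\in g).
\]
Then $\sum_uw(v,u)\le L$ for every $v$.

Let $n=\lfloor L\eta^{-C_1}\rfloor+1$, and use the colors $[n]^2$. Go through the vertices in any order. Give each $v$ the first coordinate that minimizes the total weight $w(v,u)$ of the already visited vertices $u$ with that coordinate. Choose the second coordinates in the same way, in the reverse order. Then for each $v$, the sum of $w(v,u)$ over the other vertices $u$ of its color is at most $L/n<\eta^{C_1}$. By Lemma \ref{lem:dual}, no piece is monochromatic, for any of the values $s_j$.

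Given $e$, take the least $j$ with $|e|\le s_j$. Each color appears fewer than $\eta s_j$ times in $e$. If $j=1$, then $\eta s_j=\sigma$. Otherwise $s_j<2|e|$, so $\eta s_j<|e|/L$.
\end{proof}

\section{A coloring that splits all large edges}\label{sec:3}

This section removes the upper bound on the edge size and replaces the polynomial loss of Lemma \ref{lem:split} by a constant factor.

\begin{theorem}\label{thm:robust}
There is an integer constant $A\ge2$ such that the following hold.
\begin{enumerate}
\item[(a)] For every integer $t\ge1$ there is an $r$-coloring in which every edge of size at least $At$ contains two colors at least $t$ times each.
\item[(b)] For every integer $s\ge1$ and every power of two $N$, there is a partition of $V$ into $N$ classes such that every edge of size at least $ANs$ has at least $s$ vertices in each of at least $N/A$ classes.
\end{enumerate}
\end{theorem}

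We build the partition by repeatedly cutting the classes into parts and regrouping the parts, in the spirit of repeated condensing of random sources \cite{RSW}. The regrouping uses a standard property of random bipartite graphs.

\begin{lemma}\label{lem:expander}
For all positive integers $N$ and $T$ there is a map $\varphi\colon[N]\times[T]\to[2N]$ with the following property. If $Y\subseteq[N]$, $S\subseteq[2N]$ and $|S|\le N/(5T^2)$, then $\varphi$ maps at most $3(|Y|+|S|)$ elements of $Y\times[T]$ into $S$.
\end{lemma}

\begin{proof}
Choose $\varphi$ uniformly at random. Fix $x=|S|\ge1$ and $y=|Y|\ge1$, and put $u=3(x+y)$ and $\rho=\min(x,y)/N\le1/(5T^2)$. A given pair $(Y,S)$ fails with probability at most $\binom{yT}{u}(x/2N)^u\le(T\rho)^u$. There are at most $(6/\rho)^{x+y}$ pairs of these sizes. Since $6T^3\rho^2\le1/4$, the total failure probability is at most $\sum_{x,y\ge1}4^{-x-y}<1$.
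\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:robust}]
Let $B\ge2$ be the least integer such that (a) holds with $B$ in place of $A$ for all traces of $\Hc$. It exists because $\Hc$ is finite, but it might depend on $\Hc$. We will prove (b) with a loss of $2^{O(\sqrt{\log B})}$, and deduce that $B$ is bounded.

Put $T_\ell=\ell^{4C_2+1}$ and $Q_\ell=\ell T_\ell^2$. Choose an integer constant $\ell^*\ge\max(20,r^4)$ such that for all $\ell\ge\ell^*$,
\[
Q_\ell\le2^\ell,\qquad Q_\ell\le2Q_{\ell-1},\qquad 15\ell^{-4}+6\cdot2^{-\ell}\le\ell^{-2}.
\]
Let $\ell_0=\max(\ell^*,\lceil2\sqrt{\log B}\rceil)$. Fix integers $s\ge c_0$ and $n\ge\ell_0$. For $\ell_0\le\ell\le n$ put
\[
N_\ell=2^{n-\ell},\qquad t_\ell=2^{\ell^3-\ell_0^3}s .
\]
For $\ell>\ell_0$ we have $t_\ell/t_{\ell-1}\ge2^{\ell+\ell^2}\ge T_\ell B^4$.

We consider only edges with $|e|\ge2^ns$. Such an edge is \emph{$\ell$-small} if $|e|\le2^{n+\ell^3}s$, and \emph{$\ell$-large} otherwise. For $\ell=n,n-1,\dots,\ell_0$ we construct a partition of $V$ into $N_\ell$ classes. A class is \emph{crowded} for $e$ if it contains more than $Q_\ell|e|/N_\ell$ vertices of $e$. We maintain two properties.
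\begin{enumerate}
\item[(i)] If $e$ is $\ell$-small, then at most $|e|/\ell$ of its vertices lie in crowded classes.
\item[(ii)] If $e$ is $\ell$-large, then at least $N_\ell/(4Q_\ell)$ classes contain at least $t_\ell$ of its vertices.
\end{enumerate}
The conclusion of (i) implies that
\begin{equation}\label{eq:many}
\text{at least $N_\ell/(4Q_\ell)$ classes contain at least $|e|/(4N_\ell)$ vertices of $e$.}
\end{equation}
Indeed, the classes below this size hold at most $|e|/4$ vertices of $e$, so at least $|e|/4$ vertices lie in classes that are neither below this size nor crowded. If $e$ is $\ell$-large, then $|e|/(4N_\ell)\ge t_\ell$. So for such an edge the conclusion of (i) implies that of (ii). In particular, the partition with one class works for $\ell=n$.

Suppose that we have the partition for some $\ell>\ell_0$. Write $N,T,Q$ for $N_\ell,T_\ell,Q_\ell$, and put $L=\ell^4$. We perform three operations.
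\begin{enumerate}
\item Cut each class into subclasses by applying Lemma \ref{lem:split} to the trace on it, with $L$ and $\sigma=s$.
\item Cut each subclass into $r^4$ \emph{parts} in four rounds. In round $i$, split each current set into $r$ sets by the definition of $B$, with $t=B^{4-i}t_{\ell-1}$.
\item Each class now has at most $r^4L^{C_2}\le T$ parts. Index all parts by $[N]\times[T]$, and form $2N$ new classes using the map of Lemma \ref{lem:expander}.
\end{enumerate}
Since $Q\ge20T^2$, that lemma applies to every $S$ with $|S|\le4N/Q$.

\subsubsection*{Small edges}
Let $e$ be $\ell$-small, and let $a_y$ be the number of its vertices in the old class $y$. If $y$ is not crowded, then $a_y\le Q2^{\ell+\ell^3}s\le2^Ls$. So each part of $y$ contains at most $a_y/L+s$ vertices of $e$.

Let $S$ be the set of crowded new classes. Then $|S|\le2N/Q_{\ell-1}\le4N/Q\le N$. Let $D_y$ be the number of parts of $y$ that are mapped into $S$. Lemma \ref{lem:expander} with $Y=\{y:D_y>3\}$ gives $\sum_y\max(D_y-3,0)\le3|S|$. Therefore the number of vertices of $e$ that move from uncrowded old classes into crowded new ones is at most
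\[
3\Big(\frac{|e|}L+Ns\Big)+3|S|\Big(\frac{Q|e|}{NL}+s\Big)\le\frac{15|e|}L+6Ns\le\frac{|e|}{\ell^2},
\]
where we used $Ns\le2^{-\ell}|e|$. As $1/\ell+1/\ell^2\le1/(\ell-1)$, the conclusion of (i) holds for $e$ in the new partition. By the remark after \eqref{eq:many}, this is enough even if $e$ is $(\ell-1)$-large.

\subsubsection*{Large edges}
Let $e$ be $\ell$-large, and hence $(\ell-1)$-large. Let $Y$ be the set of old classes with at least $t_\ell$ vertices of $e$, so $|Y|\ge N/(4Q)>0$. Each of them has a subclass with at least $B^4t_{\ell-1}$ vertices of $e$, and therefore has $16$ parts with at least $t_{\ell-1}$ vertices of $e$ each.

Let $S$ be the set of new classes with at least $t_{\ell-1}$ vertices of $e$. If (ii) failed for $\ell-1$, then $|S|<2N/(4Q_{\ell-1})\le N/Q\le4|Y|$. Lemma \ref{lem:expander} would give $16|Y|\le3(|Y|+|S|)\le15|Y|$, which is impossible.

\subsubsection*{Bounding $B$}
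At $\ell=\ell_0$, use \eqref{eq:many} for the small edges and (ii) for the large ones. Since $n$ was arbitrary, we obtain the following for every power of two $N$ and every integer $s\ge c_0$.
\begin{quote}
$(*)$ There is a partition into $N$ classes such that every edge of size at least $2^{\ell_0}Ns$ has at least $s$ vertices in each of at least $N/2^{\ell_0+2}$ classes.
\end{quote}
The same construction, with the same $B$, proves $(*)$ for every trace of $\Hc$.

Given a trace and $t\ge1$, apply $(*)$ with $s=c_0\ge h$ and with the least power of two $N\ge2^{\ell_0+2}r^2t$. Color each class as in the definition of $(r,h)$-colorability. An edge of size at least $8r^2c_04^{\ell_0}t$ contains two colors in each of $r^2t$ classes. So it contains the same two colors in $t$ classes. The minimality of $B$ gives $B\le8r^2c_04^{\ell_0}$, and thus
\[
\log B\le\log(8r^2c_0)+2\ell^*+2+4\sqrt{\log B}.
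\]
Hence $B$ and $\ell_0$ are bounded in terms of $r$ and $h$. This proves (a), and (b) follows from $(*)$ with $c_0s$ in place of $s$.
\end{proof}

\section{Hitting sets with the least overlap}\label{sec:4}

We now derive Theorems \ref{thm:main} and \ref{thm:linear}, with $r=q+1$. The recursion below is the one that Hirt and Maurer \cite{HM} use to simulate players in multiparty computation. It needs the robust colorings of Theorem \ref{thm:robust}, because an edge must stay large in the classes where we continue.

\begin{lemma}\label{lem:lists}
There is a constant $C_3$ such that, for all integers $k\ge2$ and $t\ge1$, there are $k$ vertex sets with overlap at most $r-1$, each containing at least $t$ vertices of every edge of size at least $k^{C_3}t$.
\end{lemma}

\begin{proof}
We prove the following by induction on $j$. If $X\subseteq V$ and $I$ is an index set with $|I|(1-\frac1{2r})^j\le r-1$, then there are sets $S_i\subseteq X$, $i\in I$, with overlap at most $r-1$, such that $|e\cap X|\ge A^jt$ implies $|e\cap S_i|\ge t$ for all $i\in I$. The lemma is the case $X=V$, $I=[k]$, $j=\lceil2r\ln k\rceil$.

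If $|I|\le r-1$, in particular if $j=0$, take $S_i=X$. Otherwise divide $I$ into $I_1,\dots,I_r$, each of size at least $\lfloor|I|/r\rfloor\ge|I|/(2r)$. Divide $X$ into $X_1,\dots,X_r$ by Theorem \ref{thm:robust}(a), applied to the trace on $X$ with parameter $A^{j-1}t$. Apply the induction hypothesis to each pair $(X_a,I\setminus I_a)$, and let $S_i$ be the union of the resulting sets with index $i$. The overlap is at most $r-1$, since the $X_a$ are disjoint.

Let $|e\cap X|\ge A^jt$ and $i\in I$. There are two values of $a$ with $|e\cap X_a|\ge A^{j-1}t$, and $i\notin I_a$ for at least one of them. Thus $|e\cap S_i|\ge t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
One direction follows from Observation \ref{obs:basic} and Lemma \ref{lem:lists} with $t=1$. For the other, take hitting sets $S_1,\dots,S_{q+1}$ with overlap at most $q$, and give each vertex $v$ a color $i$ with $v\notin S_i$. Every edge meets $S_i$, so it is not monochromatic in color $i$.
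\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let $N$ be the power of two with $k\le N<2k$, and let $D=\lceil2A/\eps\rceil$. Take the partition of Theorem \ref{thm:robust}(b) with $s=D^{C_3}$. Inside each class take $D$ sets by Lemma \ref{lem:lists} with $t=1$. Give these $ND$ sets independent uniform labels from $[k]$, and let $S_i$ be the union of those with label $i$. The overlap is at most $q$.

Let $Y$ be a set of at least $N/A$ classes and $J$ a set of more than $\eps k$ labels. The probability that no label from $J$ is used in $Y$ is at most $\exp(-\eps DN/A)\le\exp(-2N)$. There are at most $4^N$ pairs $(Y,J)$, so we can fix a labeling in which this never happens.

An edge of size at least $ANs$ meets all $D$ sets in each of at least $N/A$ classes. So it misses at most $\eps k$ of the $S_i$. Finally, $ANs\le\eps^{-C}k$ for a suitable constant $C$.
\end{proof}

\section{As many hitting sets as the size of the edges}\label{sec:5}

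For Theorem \ref{thm:overlap} we need two standard consequences of the bound on the VC-dimension in Observation \ref{obs:basic}.
\begin{enumerate}
\item[(V1)] Given at most $k$ edges, where $k\ge2$, the vertices have $k^{O(1)}$ different patterns of membership in them. This is the Sauer--Shelah lemma for the dual hypergraph \cite[Chapter 10]{matousek}.
\item[(V2)] If $|U|\le n$ and $0<\theta\le1/2$, then the edges can be divided into $\theta^{-O(1)}$ groups so that two edges of the same group differ in at most $\theta n$ vertices of $U$. This follows from Haussler's packing lemma \cite{haussler}.
\end{enumerate}

\begin{lemma}\label{lem:stage}
There is a constant $0<c<1$ such that the following holds for all sufficiently large $s$ and all $2\le k\le s^c$. There are $k$ vertex sets with overlap $(\log s)^{O(1)}$, each containing at least $s/(k(\log s)^{O(1)})$ vertices of every edge $e$ with $s/2<|e|\le s$.
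\end{lemma}

\begin{proof}
We regard the sets as colors, so a vertex may receive several colors. In this proof $e$ denotes an edge with $s/2<|e|\le s$, and $g$ an edge with $|g|\le s$. Put $R=\lfloor\log k\rfloor+1$, $\eta=1/(4R)$ and $\alpha=\eta^{C_1}$, and take the distributions $\nu_v$ of Lemma \ref{lem:dual}.

For each $v$, at most $2s/\alpha$ vertices $u$ satisfy $\Pr_{g\sim\nu_v}(u\in g)\ge\alpha/2$. With positive probability, all of them are covered by $K=\lceil(2/\alpha)\ln(4s/\alpha)\rceil$ independent samples from $\nu_v$. Fix such a set $G(v)$ of at most $K$ edges. If $f$ and $v$ are as in Lemma \ref{lem:dual}, then $f$ contains at least $\alpha s/2$ of these vertices. Thus, with $\gamma=\alpha/(2K)$, every piece $f$ contains a vertex $v$ such that $|g\cap f|\ge\gamma s$ for some $g\in G(v)$. Both $K$ and $1/\gamma$ are $(\log s)^{O(1)}$.

Define $e^0=e$ and
\[
e^{j+1}=\{v\in e^j:\ |g\cap e^j|\ge\gamma s\text{ for some }g\in G(v)\}.
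\]
The set $e^j\setminus e^{j+1}$ cannot be a piece, so it has fewer than $\eta s$ vertices. Hence $e^{R+1}\ne\emptyset$.

We add colors in $R$ rounds. Call $e$ \emph{$i$-poor} if fewer than $\gamma s/(8k)$ of its vertices have color $i$. Let $I_j(g)$ be the set of colors $i$ for which some $e$ with $|g\cap e^j|\ge\gamma s/2$ is $i$-poor after $j$ rounds. We will ensure that
\begin{equation}\label{eq:lists}
|I_j(g)|\le k/2^j\quad\text{for every }g .
\end{equation}
This is trivial for $j=0$. For $j=R$ it says that all the sets $I_R(g)$ are empty. Since $e^{R+1}\ne\emptyset$, no $e$ is then poor in any color, as required.

\subsubsection*{One round}
Let $C_4$ be the constant specified below, and put $L=\lceil k(k/\gamma)^{C_4}\rceil$. With $c=1/(2C_4+2)$ and $s$ large, we have $s/L\ge c_0$. Lemma \ref{lem:split} with $\sigma=s/L$ gives a map $\tau\colon V\to[T]$, where $T\le s^{C_2}$, that takes each value fewer than $s/L$ times on every $g$. Call the $n=Tk$ elements of $[T]\times[k]$ \emph{seeds}, and put $K'=\lceil8K\gamma^{-1}\ln(8n)\rceil=(\log s)^{O(1)}$.

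Suppose that \eqref{eq:lists} holds for some $j<R$. For each seed $x$ choose a set $P_x\subseteq[k]$ so that the following hold.
\begin{enumerate}
\item[(P1)] For every $S\subseteq[k]$ with $|S|\ge\gamma k/(2^{j+3}K)$, fewer than $k$ seeds have $P_x\cap S=\emptyset$.
\item[(P2)] For every $I\subseteq[k]$ with $|I|\le Kk/2^j$, fewer than $k$ seeds have $|P_x\cap I|\ge6KK'$.
\end{enumerate}
To see that this is possible, put each color into each $P_x$ independently with probability $\min(1,2^jK'/k)$. For a fixed $S$ or $I$, a seed is exceptional with probability at most $1/(8n)$, using Chernoff's bound for (P2). So $k$ or more seeds are exceptional with probability at most $8^{-k}$, and there are at most $2^{k+1}$ conditions.

For a vertex $v$ let $I(v)=\bigcup_{g\in G(v)}I_j(g)$. By (P2) there is a seed $x(v)$ with first coordinate $\tau(v)$ and $|P_{x(v)}\cap I(v)|<6KK'$. In round $j+1$ we give $v$ all colors of $P_{x(v)}\cap I(v)$. Over all rounds, $v$ receives at most $6KK'R=(\log s)^{O(1)}$ colors.

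\subsubsection*{The lists are halved}
Suppose that $J=I_{j+1}(g)$ has more than $k/2^{j+1}$ elements. For each $i\in J$ fix an edge $e_i$ that is still $i$-poor and has $|g\cap e_i^{j+1}|\ge\gamma s/2$. By averaging, at least $\gamma s/4$ vertices $v\in g$ lie in at least $\gamma|J|/4$ of the sets $e_i^{j+1}$. Each such $v$ has an edge $g_v\in G(v)$ for which
\[
S_v=\{i\in J:\ v\in e_i\text{ and }|g_v\cap e_i^j|\ge\gamma s\}
\]
has size at least $\gamma|J|/(4K)\ge\gamma k/(2^{j+3}K)$. Discard $v$ if it has some color $i\in J$ with $v\in e_i$. Since the $e_i$ are poor, at least $\gamma s/8$ vertices remain.

Group the remaining vertices by their pattern of membership in the $e_i$, and by the group of $g_v$ in (V2), applied to $U=\bigcup_ie_i$ with size bound $ks$ and $\theta=\gamma/(2k)$. Some group $Y$ has at least $s(\gamma/k)^{C_4}$ vertices, where $C_4$ depends only on the constants in (V1) and (V2).

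Fix $v_0\in Y$. If $v\in Y$ and $i\in S_{v_0}$, then $v\in e_i$ and $|g_v\cap e_i^j|\ge\gamma s/2$. As $e_i$ was also $i$-poor after $j$ rounds, we have $i\in I(v)$. But $v$ was not discarded, so it does not have color $i$. Thus $P_{x(v)}\cap S_{v_0}=\emptyset$ for every $v\in Y$. On the other hand, $Y\subseteq g$ and $|Y|\ge ks/L$, so $\tau$ takes at least $k$ values on $Y$. The vertices of $Y$ therefore have at least $k$ different seeds, contradicting (P1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:overlap}]
Let $m$ be large and $k=\lfloor m^c\rfloor$. Apply Lemma \ref{lem:stage} for $s=m,2m,4m,\dots$, up to the first value that is at least $k^{C_3}m$. These are $O(\log m)$ values, each with $\log s=O(\log m)$. For the larger edges apply Lemma \ref{lem:lists} with $t=m$. Take the union of the sets with the same index. For some constant $C_5$, we get $k$ sets with overlap at most $(\log m)^{C_5}$, each containing at least
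\[
m'=\Big\lceil\frac{m}{k(\log m)^{C_5}}\Big\rceil
\]
vertices of every edge of size at least $m$. There is a constant $m^*$ such that this works, and $m'\le m^{1-c/2}$, whenever $m\ge m^*$.

Repeat inside each of the $k$ sets with $m'$ in place of $m$, and continue until the parameter drops below $m^*$. This takes $O(\log\log m)$ steps. The product $\Pi$ of the overlap bounds of the steps is $2^{O((\log\log m)^2)}$. We end with at least $m/(m^*\Pi)$ hitting sets with overlap at most $\Pi$. Taking each of them $\lceil m^*\Pi\rceil$ times gives at least $m$ hitting sets with overlap $O(\Pi^2)$.
\end{proof}

\section{Other coloring rules and geometric consequences}\label{sec:6}

\subsubsection*{Forbidden sets of colors}

\begin{proof}[Proof of Theorem \ref{thm:rules}]
Suppose that $\Gamma=A_1\cup\dots\cup A_q$ with $A_i\in\Ac$. Given a coloring as in the first statement, replace each color by the index of some $A_i$ containing it. This is a proper $q$-coloring. As $\cf(\Fc)>q$, the first statement fails.

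Now suppose that the second statement holds. List the members of $\Ac$ as $A_1,\dots,A_k$ with $k\ge2$, repeating one if necessary. Take hitting sets $S_1,\dots,S_k$ by Theorem \ref{thm:main}. Each vertex $v$ lies in at most $q$ of them, so it can be given a color outside $\bigcup_{i:\,v\in S_i}A_i$. Every edge meets $S_i$, and hence has a color outside $A_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:colors}]
For the first statement, forbid all sets of at most $k-1$ colors. Then $q$ forbidden sets can cover $\Gamma$ exactly when $|\Gamma|\le q(k-1)$.

For the second, let $D=\lceil A/\eps^2\rceil$. By Theorem \ref{thm:rules} there is an $s$ such that each member of $\Fc$ has a $D$-coloring with at least $D/q$ colors on every edge of size at least $s$. Take the partition of Theorem \ref{thm:robust}(b) with this $s$ and with $n\le N<2n$. Color each class in this way, using $D$ colors of its own. Then map the $ND$ colors independently and uniformly to $[n]$.

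Let $Y$ be a set of at least $N/A$ classes, and let $S\subseteq[n]$ have size less than $(1/q-\eps)n$. By Hoeffding's inequality, the probability that at least $|Y|D/q$ of the colors of $Y$ are mapped into $S$ is at most $\exp(-2\eps^2|Y|D)\le\exp(-2N)$. So for some map this happens for none of the at most $4^N$ pairs $(Y,S)$. Then every edge of size at least $ANs$ has at least $(1/q-\eps)n$ colors.
\end{proof}

\subsubsection*{Unions of hypergraphs}

The chromatic number of a union of two hypergraphs can be the product of their chromatic numbers. For hereditary families, $\cf-1$ is subadditive instead. This extends a lemma of Dam\'asdi and P\'alv\"olgyi \cite{three} on unions of polychromatically colorable hypergraphs, and we choose the colors in the same way as they do.

\begin{corollary}
Let $\Fc_1,\Fc_2$ be hereditary with $\cf(\Fc_i)\le q_i+1$ and $q_i\ge1$. The family of all unions of a member of $\Fc_1$ and a member of $\Fc_2$ on a common vertex set has $\cf\le q_1+q_2+1$.
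\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} to both hypergraphs with $k=q_1+q_2+1$, obtaining sets $S_i$ and $S_i'$. Give each vertex a color $i$ such that it lies in neither $S_i$ nor $S_i'$. Every edge meets $S_i\cup S_i'$, so it is not monochromatic in color $i$.
\end{proof}

\subsubsection*{Translates and disks}

\begin{proof}[Proof of Corollary \ref{cor:geom}]
Dam\'asdi and P\'alv\"olgyi \cite{three} proved that for every plane convex body there is an $m$ such that every finite point set can be three-colored with no monochromatic translate containing at least $m$ points. Since $p\in K+x$ is equivalent to $x\in p-K$, their theorem for $-K$ shows that the dual hypergraphs of translates of $K$ have $\cf\le3$. Smorodinsky \cite{smorodinsky} proved that every finite family of disks can be four-colored so that each point covered at least twice is covered by two colors. Apply Theorem \ref{thm:main} with $q=2$ and $q=3$, respectively.
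\end{proof}

By \cite{unsplittable}, overlap two cannot be improved for unit disks. For points and arbitrary disks we have $\cf=4$ by \cite{disks}. So every finite point set has $k$ subsets with overlap at most three, each of which meets all disks containing at least $k^C$ of the points. For $k\ge3$, overlap two is impossible in general, whatever number replaces $k^C$.

\section{Open questions}\label{sec:7}

The main remaining question is whether $k^C$ can be replaced by $Ck$ in Theorem \ref{thm:main}. For $q=1$ this asks whether $m_2<\infty$ implies $m_k=O(k)$. A bound $k^{1+o(1)}$ would already be interesting, and so would an exponent that does not depend on the family.

A weaker question is whether the overlap in Theorem \ref{thm:overlap} can be made constant. For example, does every finite $m$-fold covering by disks contain $m$ coverings that use each disk a bounded number of times?

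Finally, our constants grow quickly with $h$. Can the constant $A$ in Theorem \ref{thm:robust} be polynomial in $h$ when $r$ is fixed?

\small
\begin{thebibliography}{99}

\bibitem{ranges} G.~Aloupis, J.~Cardinal, S.~Collette, S.~Langerman and S.~Smorodinsky. Coloring geometric range spaces. \emph{Discrete Comput. Geom.} 41, 2009.

\bibitem{berge} C.~Berge. Balanced matrices. \emph{Math. Programming} 2, 1972.

\bibitem{octants} J.~Cardinal, K.~Knauer, P.~Micek and T.~Ueckerdt. Making octants colorful and related covering decomposition problems. \emph{SIAM J. Discrete Math.} 28, 2014.

\bibitem{CG} D.~Conlon and W.~T. Gowers. Combinatorial theorems in sparse random sets. \emph{Ann. of Math.} 184, 2016.

\bibitem{survey} G.~Dam\'asdi, B.~Keszegh, J.~Pach, D.~P\'alv\"olgyi and G.~T\'oth. Coloring geometric hypergraphs: a survey. arXiv:2512.09509, 2025.

\bibitem{disks} G.~Dam\'asdi and D.~P\'alv\"olgyi. Realizing an $m$-uniform four-chromatic hypergraph with disks. \emph{Combinatorica} 42, 2022.

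\bibitem{three} G.~Dam\'asdi and D.~P\'alv\"olgyi. Three-chromatic geometric hypergraphs. arXiv:2112.01820, 2021.

\bibitem{GV} M.~Gibson and K.~Varadarajan. Optimally decomposing coverings with translates of a convex polygon. \emph{Discrete Comput. Geom.} 46, 2011.

\bibitem{haussler} D.~Haussler. Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis dimension. \emph{J. Combin. Theory Ser. A} 69, 1995.

\bibitem{HM} M.~Hirt and U.~Maurer. Player simulation and general adversary structures in perfect multiparty computation. \emph{J. Cryptology} 13, 2000.

\bibitem{majority} S.~Kreutzer, S.~Oum, P.~Seymour, D.~van der Zypen and D.~R. Wood. Majority colourings of digraphs. \emph{Electron. J. Combin.} 24, 2017.

\bibitem{matousek} J.~Matou\v{s}ek. \emph{Lectures on Discrete Geometry}. Springer, 2002.

\bibitem{unsplittable} J.~Pach and D.~P\'alv\"olgyi. Unsplittable coverings in the plane. \emph{Adv. Math.} 302, 2016.

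\bibitem{oldsurvey} J.~Pach, D.~P\'alv\"olgyi and G.~T\'oth. Survey on decomposition of multiple coverings. In \emph{Geometry---Intuitive, Discrete, and Convex}. Springer, 2013.

\bibitem{note} D.~P\'alv\"olgyi. Note on polychromatic coloring of hereditary hypergraph families III. arXiv:2611.28664, 2026.

\bibitem{RSW} O.~Reingold, R.~Shaltiel and A.~Wigderson. Extracting randomness via repeated condensing. \emph{SIAM J. Comput.} 35, 2006.

\bibitem{RR} V.~R\"odl and A.~Ruci\'nski. Threshold functions for Ramsey properties. \emph{J. Amer. Math. Soc.} 8, 1995.

\bibitem{smorodinsky} S.~Smorodinsky. On the chromatic number of geometric hypergraphs. \emph{SIAM J. Discrete Math.} 21, 2007.

\end{thebibliography}
\end{document}
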